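\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Plancherel-Rotach Asymptotics in Several Variables]
{Plancherel-Rotach Asymptotics of Multivariate Orthogonal Polynomials
with Convex Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the strong asymptotics of the orthonormal polynomials in $N$ variables for the weight $e^{-V/h}$ on $\R^N$, with $V$ smooth and strongly convex. The potential need not be separable, symmetric, analytic, or close to a solvable case. Each polynomial whose multi-degree lies deep in the positive orthant is a sum of oscillating waves, carried by a Lagrangian torus that solves a convex variational problem. The expansion holds to all orders, uniformly on $\R^N$. As an application, we obtain a Plancherel-Rotach formula for every fixed weight $e^{-Q}$, where $Q$ is a polynomial whose leading form has positive definite Hessian away from the origin.
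\end{abstract}

\maketitle

\section{Introduction}\label{sec1}
Two classical formulas describe orthogonal polynomials of large degree in one variable: that of Szeg\H{o} for weights on an interval, and that of Plancherel and Rotach for the Hermite weight \cite{sze}. The second was extended by Deift, Kriecherbauer, McLaughlin, Venakides and Zhou to all weights $e^{-Q}$ with $Q$ a polynomial of even degree and positive leading coefficient \cite{dkmvz1}, and to varying weights $e^{-nV}$ \cite{dkmvz2}. Nonanalytic potentials are treated in \cite{lev-lub}, and weights on the complex plane in \cite{hed-wen}.

In several variables, formulas of comparable strength are known for weights with a special structure. Ruijsenaars \cite{rui} and van Diejen \cite{die1,die2} considered Weyl group invariant weights $1/(\mathcal{C}(x)\mathcal{C}(-x))$ on a torus, with $\mathcal{C}$ a product of one-dimensional $c$-functions. They proved that the polynomials approach a sum of plane waves with coefficients $\mathcal{C}$, one for each element of the Weyl group. Exact formulas exist for certain weights of Bernstein-Szeg\H{o} type \cite{dgix}. For general weights, pluripotential theory yields $n$th root asymptotics of leading coefficients \cite{blo1,blo2,wit} and weak limits of Christoffel functions \cite{bbw}, but it does not describe the values of an individual polynomial. Even for $\exp(-x_1^4-x_1^2x_2^2-x_2^4)$, whose recurrence relations were studied in \cite{bcp}, we know of no earlier asymptotic formula for the polynomials.

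Our purpose is to supply such a formula for convex potentials in any number of variables. The main observation is that the factorization assumed in \cite{rui,die1,die2} has a counterpart for every such weight, once the weight is pulled back to a suitable $N$-dimensional torus. This torus depends on the multi-degree, and it depends nonlinearly on the potential. The sum over the Weyl group is replaced by a sum over the points of the torus that lie above $x$. The tori are the level sets of a completely integrable system, and the polynomials turn out to be joint eigenfunctions of its quantization, to all orders in $h$.

The proof draws on several earlier ideas. We start from Freud's equations for the recurrence coefficients \cite{fre}, whose positivity properties were exploited in one variable by Magnus \cite{mag}. The tori are built by applying an extremal problem for analytic discs $N$ times in succession. The use of convexity and of Hopf's lemma in each step follows Lempert \cite{lem}, and the first step is a weighted analogue of the extremal ellipses of \cite{blm}. The factorization on the torus is that of Helson and Lowdenslager \cite{hel-low}. Superpositions of Gaussians along a Lagrangian manifold go back to Karasev \cite{kar} and to Paul and Uribe \cite{pau-uri}.

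Some limits on the scope should be noted. The components of the multi-degree tend to infinity at comparable rates, and we do not treat the walls of the orthant. The argument $x$ is real, and outside the oscillatory region we only show that the weighted polynomial is smaller than every power of $h$. Finally, we orthogonalize all monomials in a graded total order, so our results do not contain those on symmetric polynomials quoted above.

Section \ref{sec2} introduces the polynomials and the tori. The main theorems are stated in Section \ref{sec3} and applied to fixed weights in Section \ref{sec4}. Section \ref{sec5} constructs the asymptotic functions, Section \ref{sec6} analyzes the recurrence relations, and Section \ref{sec7} combines the two to prove the theorems.

\section{Multivariate Orthogonal Polynomials}\label{sec2}
\subsection{Ordered Monomials}
We write $\langle x,y\rangle=\sum_jx_jy_j$, also for complex vectors, and $e_1,\ldots,e_N$ for the standard basis. Fix linearly independent vectors $w_1,\ldots,w_N\in\Z^N$ with $w_1=(1,\ldots,1)$, and order $\Z^N$ by
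\[
k\succ l\iff\text{the first nonzero number among }\langle w_1,k-l\rangle,\ldots,\langle w_N,k-l\rangle\text{ is positive}.
\]
The choice $w_i=e_{i-1}$, $i\geq2$, gives the graded lexicographic order. Let $\Lambda=\{0,1,2,\ldots\}^N$, $\R_+=(0,\infty)$, $\rho=(\frac12,\ldots,\frac12)$ and $|\lambda|_1=\sum_j\lambda_j$.

Let $\T=\R/2\pi\Z$, and let $dm$ denote normalized Haar measure. For a function $f$ on $\T^N$ we put
\[
\hat f(k)=\int f(t)e^{-i\langle k,t\rangle}dm(t),\qquad
f_-(t)=\sum_{k\prec0}\hat f(k)e^{i\langle k,t\rangle}.
\]
The \emph{spectrum} of $f$ is the support of $\hat f$.

\subsection{Orthogonality}
An \emph{admissible family} is a compact subset $\mathcal{F}$ of a finite-dimensional space of real smooth functions on $\R^N$, with the following two properties. Every derivative of these functions has at most polynomial growth. Moreover, there are $c_0,r_0>0$ such that
\begin{equation}\label{infty}
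\nabla^2V(x)\geq c_0\qquad\text{for all }|x|\geq r_0\text{ and }V\in\mathcal{F}.
\end{equation}
In particular $\langle x,\nabla V(x)\rangle\geq c|x|^2-C$. We call $V\in\mathcal{F}$ \emph{regular} if $\nabla^2V(x)$ is positive definite for every $x\neq0$. The reader may think of a single potential with $\nabla^2V\geq c_0$ everywhere. Families are needed for the application in Section \ref{sec4}.

For $0<h\leq1$ let $\Delta=e^{-V/h}$. The orthonormal polynomials are defined by
\[
P_\lambda(x)=\sum_{\mu\in\Lambda,\,\mu\preceq\lambda}a_{\lambda\mu}x^\mu,\qquad a_{\lambda\lambda}>0,\qquad
\int_{\R^N}P_\lambda P_\mu\,\Delta\,dx=\delta_{\lambda\mu}.
\]
We set
\[
\psi_\lambda=\Delta^{1/2}P_\lambda,\qquad\theta_\lambda=h(\lambda+\rho).
\]
The $\psi_\lambda$ are real Schwartz functions. The inner product and norm of $L^2(\R^N)$ are denoted by $(\cdot,\cdot)$ and $\|\cdot\|$.

\subsection{The Tori}
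Let $\mathcal{B}_j=\{k\in\Z^N\mid-e_j\preceq k\preceq e_j\}$. Let $\Pi$ be the projection in $L^2(\T^N;\C^N)$ that retains, in the $j$th component, the frequencies in $\mathcal{B}_j$. Given $\theta\in\R_+^N$, we look for $q:\T^N\to\R^N$ such that
\begin{equation}\label{torus}
q=\Pi q,\qquad a_j:=\hat q_j(e_j)>0,\qquad
\Pi\,\nabla V(q)=\Bigl(\frac{2\theta_j}{a_j}\cos t_j\Bigr)_{j=1}^N.
\end{equation}
These are the Euler-Lagrange equations of the functional
\[
\int_{\T^N}V(q)\,dm-2\sum_{j=1}^N\theta_j\log a_j,
\]
which is convex when $V$ is. To a solution we attach
\begin{equation}\label{pS}
p=\im\,[\nabla V(q)]_-,\qquad S=\langle\theta,t\rangle+\im\,[V(q)]_-,\qquad
J_\epsilon=\det(-iq'-\epsilon p').
\end{equation}
Here $q'=(\partial q_k/\partial t_j)_{k,j}$, and similarly for $p'$.

\begin{proposition}[Lagrangian Tori]\label{tori:prp}
Let $V_0\in\mathcal{F}$ be regular, and let $\Omega$ be an open box with compact closure in $\R^N_+$.
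\begin{itemize}
\item[(i)] For $V=V_0$ and each $\theta\in\R_+^N$, Eq.~\eqref{torus} has a unique smooth solution $q(\theta,t)$. It is even in $t$ and smooth in $(\theta,t)$.
\item[(ii)] For $V\in\mathcal{F}$ near $V_0$, this solution continues to a smooth even solution on $\overline\Omega\times\T^N$, whose derivatives depend continuously on $V$.
\item[(iii)] The map $\kappa=(q,p)$ embeds $\Omega\times\T^N$ into $\R^{2N}$, and
\[
\sum_jdp_j\wedge dq_j=\sum_jd\theta_j\wedge dt_j,\qquad
\partial_{t_j}S=\langle p,\partial_{t_j}q\rangle.
\]
\item[(iv)] For $\epsilon>0$, the function $J_\epsilon$ has no zeros, is positive at $t=0$, and has winding number one in each variable $t_j$.
\end{itemize}
\end{proposition}

We let $J_\epsilon^{1/2}$ be the continuous square root for $t\in\R^N$, $\epsilon\geq0$ that is positive when $t=0$ and $\epsilon>0$. It changes sign under $t_j\to t_j+2\pi$. The $c$-function of the torus is
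\begin{equation}\label{cf}
\mathcal{C}(t)=\exp\frac1h\Bigl([V(q)]_-(t)+\frac12\int V(q)\,dm\Bigr).
\end{equation}
Since $q$ is even, it factorizes the weight:
\[
\Delta(q(t))=\frac{1}{\mathcal{C}(t)\,\mathcal{C}(-t)}.
\]

\section{Asymptotic Formulas}\label{sec3}
Fix an admissible family $\mathcal{F}$, a regular $V_0\in\mathcal{F}$, and a compact set $\Theta\subset\R_+^N$. Choose open boxes with $\Theta\subset\Omega'\Subset\Omega\Subset\R_+^N$. All estimates in this section refer to $h\to0$. They are uniform for $V$ in a fixed neighborhood of $V_0$ in $\mathcal{F}$ and for all $\lambda$ with $\theta_\lambda\in\Theta$.

With $q$, $\mathcal{C}$ and $J_0$ evaluated at $\theta=\theta_\lambda$, we define
\begin{equation}\label{asf}
P_\lambda^\infty(x)=\frac{1}{(2\pi)^{N/2}}\sum_{t\in\T^N,\ q(t)=x}
\frac{\mathcal{C}(t)\,e^{i\langle\lambda+\rho,t\rangle}}{J_0^{1/2}(t)}.
\end{equation}
The sum is finite unless $x$ lies on the \emph{caustic}, the compact null set of critical values of $q$. We call $x$ \emph{$\delta$-noncaustic} if $|\det q'(t)|\geq\delta$ whenever $|q(t)-x|\leq\delta$. For a given torus, every closed set disjoint from the caustic consists of such points for some $\delta>0$.

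\begin{theorem}[Asymptotic Formula A]\label{A:thm}
For every $\delta>0$,
\[
\Delta^{1/2}(x)\bigl(P_\lambda(x)-P_\lambda^\infty(x)\bigr)=O(h)
\]
uniformly over the $\delta$-noncaustic points $x\in\R^N$.
\end{theorem}

The term of $\Delta^{1/2}P_\lambda^\infty$ labeled by $t$ equals $(2\pi)^{-N/2}e^{iS(t)/h}/J_0^{1/2}(t)$, so it is of order one. The terms labeled by $t$ and $-t$ combine into a cosine.

To cross the caustic and to reach higher orders, we put
\begin{align}
\Phi(x,t)&=S(t)+\langle p(t),x-q(t)\rangle+\tfrac i2|x-q(t)|^2,\notag\\
K_\lambda[b](x)&=h^{-N/2}\int_{\T^N}e^{i\Phi(x,t)/h}\,\overline{J_1^{1/2}(t)}\,b(\theta_\lambda,t)\,dm(t),\label{K}
\end{align}
again at $\theta=\theta_\lambda$. The integrand is periodic, because both $e^{iS/h}$ and $J_1^{1/2}$ change sign under $t_j\to t_j+2\pi$.

\begin{theorem}[Asymptotic Formula B]\label{B:thm}
There are smooth functions $b_0=1,b_1,b_2,\ldots$ on $\Omega'\times\T^N$, independent of $h$, such that for every $M$ the remainder
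\[
\mathcal{E}_\lambda^{(M)}=\Delta^{1/2}P_\lambda-\sum_{m<M}h^mK_\lambda[b_m]
\]
satisfies $\|\mathcal{E}_\lambda^{(M)}\|=O(h^M)$ and $\sup_{\R^N}|\mathcal{E}_\lambda^{(M)}|=O(h^{M-N/2})$.
\end{theorem}

Classical families, such as the Koornwinder-Macdonald polynomials, are joint eigenfunctions of $N$ commuting operators. The next theorem shows that this holds asymptotically for all of our weights. We denote by $G^W=G^W(x,-ih\nabla)$ the Weyl quantization of a function $G$ on $\R^{2N}$ \cite{zwo}.

\begin{theorem}[Asymptotic Integrability]\label{C:thm}
There are formal series $I_j=I_{j,0}+h^2I_{j,2}+h^3I_{j,3}+\cdots$, $j=1,\ldots,N$, with real coefficients in $C_c^\infty(\R^{2N})$ and $I_{j,0}\circ\kappa=\theta_j$ on $\Omega'\times\T^N$, such that for every $M$
\[
\Bigl\|\sum_{m<M}h^mI_{j,m}^W\psi_\lambda-h(\lambda_j+\tfrac12)\psi_\lambda\Bigr\|=O(h^M).
\]
The Moyal commutators of the $I_j$ vanish on $\kappa(\Omega'\times\T^N)$.
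\end{theorem}

For a separable potential $V=\sum_jv_j(x_j)$, one has $q_j=\xi_j+2a_j\cos t_j$, and Eq.~\eqref{torus} reduces to the Mhaskar-Rakhmanov-Saff equations for the endpoints $\xi_j\pm2a_j$. The sum \eqref{asf} then runs over an orbit of the group $\Z_2^N$ of sign changes, and it is the product of the known one-variable formulas. In general no finite group organizes the sum.

\section{Specialization to Freud Weights}\label{sec4}
Let $Q$ be a real polynomial of degree $2d\geq2$ whose leading form $Q_0$ has positive definite Hessian on $\R^N\setminus\{0\}$. The lower order terms are arbitrary, so $Q$ need not be convex. Let $P_\lambda^Q$ be the orthonormal polynomials for the fixed weight $e^{-Q}$. Put
\[
n=|\lambda|_1,\qquad h=1/n,\qquad V_n(x)=n^{-1}Q(n^{1/2d}x).
\]
The $V_n$ and their regular limit $Q_0$ form an admissible family. A change of variables gives $\psi_\lambda$, for the potential $V_n$, in terms of $P^Q_\lambda$. This proves the following result.

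\begin{corollary}[Asymptotics for Freud Weights]\label{freud:cor}
Let $\epsilon>0$. As $n\to\infty$ with $\min_j\lambda_j\geq\epsilon n$, Theorems \ref{A:thm}--\ref{C:thm} hold with $V=V_n$ and $h=1/n$ for the functions
\[
\psi_\lambda(x)=n^{N/4d}\,P^Q_\lambda(n^{1/2d}x)\,e^{-Q(n^{1/2d}x)/2}.
\]
\end{corollary}

For $N=1$ the hypothesis on $Q$ is that of \cite{dkmvz1}. For $N=2$ the corollary covers, for instance, $x_1^4+\gamma x_1^2x_2^2+x_2^4$ with $0<\gamma<6$, plus any cubic polynomial.

\section{The Asymptotic Functions}\label{sec5}
We first prove Proposition \ref{tori:prp} and then study the integrals \eqref{K}.

\subsection{Circular Symmetrization}
\begin{lemma}\label{toep:lem}
Let $r>n/2$, and let $B\in H^r(\T^n)$ take values in real symmetric matrices. Let $\mathsf{P}$ be an orthogonal projection of the space of real vector-valued $L^2$ functions that commutes with translations. If $\int\langle Bg,g\rangle dm\geq c\int|g|^2dm$ on the range of $\mathsf{P}$, with $c>0$, then $\mathsf{P}B$ is an automorphism of $\mathsf{P}H^r$.
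\end{lemma}
\begin{proof}
The operator is invertible on $\mathsf{P}L^2$, hence injective on $\mathsf{P}H^r$. With $D=(1-\sum_j\partial_j^2)^{r/2}$ we have $D\mathsf{P}BD^{-1}=\mathsf{P}B+\mathsf{P}[D,B]D^{-1}$. The last term is compact on $L^2$ for smooth $B$, and therefore for all $B$ by approximation in the algebra $H^r$. Thus the index is zero.
\end{proof}

\begin{lemma}\label{hopf:lem}
Let $\gamma\in C^\infty(\T)$ have no positive frequencies. If $\re\gamma\geq0$ and $\gamma(0)=\gamma'(0)=0$, then $\re\gamma=0$.
\end{lemma}
\begin{proof}
The function $\gamma$ extends antiholomorphically to the disc. Its real part is a nonnegative harmonic function that vanishes, together with its gradient, at a boundary point. Hopf's lemma applies.
\end{proof}

Let $\mathcal{W}$ be the class of real smooth functions $W$ on $\C^N$ whose real Hessian satisfies $c\leq\nabla^2W\leq C$ for some $c,C>0$. We write $\partial W=(\partial W/\partial z_j)_j$. For $w\in\Z^N$, let $R_s$ be the diagonal matrix with entries $e^{is\langle w,e_j\rangle}$. Let $L^2_-\subset L^2(\T;\C^N)$ consist of the functions with only negative frequencies, and define
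\begin{equation}\label{sym}
W^\sharp(z)=\min_{g\in L^2_-}\int_\T W\bigl(R_s(z+g(s))\bigr)\,dm(s).
\end{equation}

\begin{lemma}\label{sym:lem}
If $W\in\mathcal{W}$, then $W^\sharp\in\mathcal{W}$ and $W^\sharp\circ R_s=W^\sharp$. There is a smooth injective map $\phi:\C^N\to\C^N$ such that, for each $z$, the functions
\begin{equation}\label{neg}
s\mapsto R_{-s}\phi(R_sz)-z,\qquad s\mapsto R_s\,(\partial W)(\phi(R_sz))-\partial W^\sharp(z)
\end{equation}
belong to $L^2_-$. Every diagonal unitary matrix that preserves $W$ preserves $W^\sharp$ and commutes with $\phi$.
\end{lemma}
\begin{proof}
By strong convexity there is a unique minimizer $g_z$. Put $f_z(s)=R_s(z+g_z(s))$. The minimizer is characterized by the condition that $R_s\partial W(f_z(s))$ has no positive frequencies. Using this for two points $z,\tilde z$, we get
\begin{align*}
c\|f_z-f_{\tilde z}\|_{L^2}^2&\leq2\re\int\langle\partial W(f_z)-\partial W(f_{\tilde z}),R_s(z-\tilde z)\rangle\,dm\\
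&\leq C\|f_z-f_{\tilde z}\|_{L^2}|z-\tilde z|.
\end{align*}
So $z\mapsto f_z$ is Lipschitz into $L^2$. Uniqueness gives $f_z(s+r)=f_{R_rz}(s)$, and hence $f_z\in H^1$. By Lemma \ref{toep:lem}, the implicit function theorem applies in $H^1$ to the equation characterizing $g_z$. Thus $z\mapsto f_z\in H^1$ is smooth. It follows that $W^\sharp$ and $\phi(z):=f_z(0)$ are smooth, and $f_z(s)=\phi(R_sz)$. Differentiating the minimum gives $\partial W^\sharp(z)=\int R_s\partial W(f_z)\,dm$, which proves \eqref{neg}. The invariance statements follow from uniqueness.

The integral in \eqref{sym} minus $\frac c2|z|^2$ is jointly convex in $(z,g)$, and the integral minus $\frac C2|z|^2$ is concave in $z$. Both properties pass to the minimum over $g$, so $W^\sharp\in\mathcal{W}$.

Finally, suppose that $\phi(z)=\phi(\tilde z)$, and let
\[
\gamma=\langle\partial W(f_z)-\partial W(f_{\tilde z}),f_z-f_{\tilde z}\rangle.
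\]
This function has no positive frequencies, it has a double zero at $s=0$, and $2\re\gamma\geq c|f_z-f_{\tilde z}|^2$. Lemma \ref{hopf:lem} gives $f_z=f_{\tilde z}$, whence $z=\tilde z$.
\end{proof}

\subsection{The Tori of a Regular Potential}\label{sec52}
Let $V$ be regular, and let $\theta$ range over a compact subset of $\R_+^N$.

\emph{Step 1: ellipses.} For $v=(\xi,z)\in\R^N\times\C^N$ put
\[
F(v)=\int_\T V\bigl(\xi+2\re(ze^{is})\bigr)\,dm(s).
\]
A nonzero trigonometric polynomial has finitely many zeros, so $\nabla^2F(v)$ is positive definite for $v\neq0$. The quantity $v\cdot\nabla F(v)$ tends to $0$ as $v\to0$ and to $\infty$ as $|v|\to\infty$. Choose $r_1<r_2$ such that it is less than $2|\theta|_1$ for $|v|=r_1$ and greater than $2|\theta|_1$ for $|v|=r_2$.

We modify $F$ outside this shell, setting $\tilde F=\chi_2F+\epsilon|v|^2\chi_1+Lg(|v|^2)$. Here $\chi_1,\chi_2$ are smooth radial cutoff functions of compact support, $\chi_1$ equals $1$ near $0$ and is supported in $|v|<r_1$, and $\chi_2=1$ for $|v|\leq2r_2$. The function $g$ is smooth and convex, zero on $[0,r_2^2]$, positive beyond, and affine near infinity. For small $\epsilon>0$ and large $L$, the Hessian of $\tilde F$ lies between two positive constants. By convexity, $v\cdot\nabla\tilde F(v)$ increases along rays wherever it is positive. Hence
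\begin{equation}\label{shell}
v\cdot\nabla\tilde F(v)=2|\theta|_1\quad\Longrightarrow\quad r_1<|v|<r_2,\ \text{ so that $\tilde F=F$ near $v$}.
\end{equation}
Let $W_1(z)=\min_\xi\tilde F(\xi,z)$, attained at $\xi(z)$. Both functions are smooth and invariant under $z\to e^{is}z$. As in Lemma \ref{sym:lem}, $W_1\in\mathcal{W}$.

\emph{Step 2: iteration.} For $l=2,\ldots,N$, apply Lemma \ref{sym:lem} to $W_{l-1}$ with $w=w_l$, and call the results $W_l$ and $\phi_l$. Then $W_l$ is invariant under the circles generated by $w_1,\ldots,w_l$, and $\phi_l$ commutes with the first $l-1$ of them. In particular, $W_N$ depends only on $|z_1|,\ldots,|z_N|$. Let $a=a(\theta)$ be the minimizer of $W_N(a)-2\sum_j\theta_j\log a_j$ on $\R_+^N$. It is smooth in $\theta$ and determines $\theta$. Define functions on $\T^N$ by
\[
z^{(N)}=(a_je^{it_j})_j,\qquad z^{(l-1)}=\phi_l(z^{(l)}),\qquad\zeta^{(l)}=\partial W_l(z^{(l)}).
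\]
By the choice of $a$, we have $\zeta^{(N)}_j=\theta_ja_j^{-1}e^{-it_j}$.

By equivariance, every $k$ in the spectrum of $z_j^{(l)}$ satisfies $\langle w_i,k-e_j\rangle=0$ for $i\leq l$. Now apply \eqref{neg} along the circles $s\mapsto t+sw_l$. It shows that every $k$ in the spectrum of $z_j^{(l-1)}-z_j^{(l)}$ satisfies $\langle w_l,k-e_j\rangle<0$, and therefore $k\prec e_j$. The same argument applies to $\zeta_j^{(l)}$ with $-e_j$ in place of $e_j$. Writing $z=z^{(1)}$ and $\zeta=\zeta^{(1)}$, we conclude that
\begin{equation}\label{lead}
z_j=a_je^{it_j}+\text{lower terms},\qquad\zeta_j=\theta_ja_j^{-1}e^{-it_j}+\text{lower terms},
\end{equation}
where ``lower'' refers to the order of the frequencies.

\emph{Step 3: the solution.} The function $\langle z,\zeta\rangle$ is real, since $W_1$ is invariant under $z\to e^{is}z$. By \eqref{lead} it has spectrum in $\{k\preceq0\}$ and mean $|\theta|_1$, so it equals $|\theta|_1$. In particular $z$ never vanishes, and \eqref{shell} applies to $v=(\xi(z),z)$. Put $q=\xi(z)+2\re z$. Then
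\begin{equation}\label{ellipse}
q(t+sw_1)=\xi(z(t))+2\re(z(t)e^{is}).
\end{equation}
Call $\langle w_1,k\rangle$ the degree of the frequency $k$. The part of $q$ of positive degree is $z$. The parts of $\nabla V(q)$ of degree $0$ and $-1$ are $\nabla_\xi F=0$ and $\partial_zF=\zeta$, respectively. Since $q$ and $\nabla V(q)$ are real, \eqref{lead} yields \eqref{torus}.

If $\tilde q$ is a second solution, then
\[
\int\langle\nabla V(q)-\nabla V(\tilde q),q-\tilde q\rangle\,dm=2\sum_j\theta_j(a_j^{-1}-\tilde a_j^{-1})(a_j-\tilde a_j)\leq0,
\]
so $\tilde q=q$ by strict convexity. Since $q(-t)$ is also a solution, $q$ is even. This proves Proposition \ref{tori:prp}(i).

\emph{Step 4: injectivity.} Put $A=[\nabla V(q)]_-=\frac12\nabla V(q)+ip$. Its frequencies have degree at most $-1$. Suppose that $\kappa(\theta,t)=\kappa(\tilde\theta,\tilde t)$. Restrict $q,A$ to the circle $(\theta,t+sw_1)$, and let $\tilde q,\tilde A$ be their restrictions to $(\tilde\theta,\tilde t+sw_1)$. Lemma \ref{hopf:lem} applies to $\gamma=\langle A-\tilde A,q-\tilde q\rangle$ and gives $q=\tilde q$ on the circle. By \eqref{ellipse}, $z^{(1)}$ takes the same value at the two points. So does $z^{(N)}$, because the $\phi_l$ are injective. Hence $(\theta,t)=(\tilde\theta,\tilde t)$.

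\subsection{Perturbation of the Potential}
Let $q^0$ be the solution for $V_0$, and put
\[
\Gamma_0(x,y)=\int_0^1\nabla^2V(y+s(x-y))\,ds.
\]

\begin{lemma}\label{coer:lem}
There is $c>0$ with the following property. Let $V\in\mathcal{F}$ be near $V_0$, let $\theta\in\overline\Omega$, and let $y:\T^N\to\R^N$ be continuous and uniformly near $q^0(\theta,\cdot)$. Then there is a continuous function $\eta$ such that $\Gamma_0(x,y(t))\geq\eta(t)$ for all $x\in\R^N$, and
\[
\int\eta|f|^2dm\geq c\int|f|^2dm
\]
for all $f$ with spectrum in $\{k\mid|\langle w_1,k\rangle|\leq1\}$.
\end{lemma}
\begin{proof}
Let $\omega(x)\geq0$ be the smaller of $c_0$ and the least eigenvalue of $\nabla^2V_0(x)$. Put $\eta_0(y)=\frac13\inf\{\omega(x)\mid|x|\geq|y|/2\}$. This function is continuous, and positive for $y\neq0$. Given $\epsilon>0$, \eqref{infty} gives $\nabla^2V\geq\omega-\epsilon$ on all of $\R^N$ for $V$ near $V_0$. At least a third of any segment starting at $y$ lies in $\{|x|\geq|y|/2\}$. Hence $\Gamma_0(x,y)\geq\eta_0(y)-\epsilon$, and we take $\eta(t)=\eta_0(y(t))-\epsilon$.

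On each circle $s\mapsto t+sw_1$, the function $f$ lies in the span of $1,e^{\pm is}$. On the same circle, $q^0$ is nonconstant of degree one by \eqref{ellipse}, so $\eta_0(q^0)>0$ except at two points at most. By compactness, $\int\eta_0(q^0)|f|^2ds\geq2c\int|f|^2ds$ on every such circle, with a uniform $c>0$. It remains to average over $t$ and to make $\epsilon$ and $y-q^0$ small.
\end{proof}

The linearization of \eqref{torus} is the operator
\begin{equation}\label{lin}
\mathcal{L}g=\Pi\,\nabla^2V(q)g+\Bigl(\theta_ja_j^{-2}\sum_\pm\hat g_j(\pm e_j)e^{\pm it_j}\Bigr)_{j=1}^N.
\end{equation}
Suppose that $r>N/2$, $q\in H^r$, and $(V,q)$ is near $(V_0,q^0)$ as in Lemma \ref{coer:lem}. The first term of \eqref{lin} is invertible on $\Pi H^r$ by Lemmas \ref{toep:lem} and \ref{coer:lem}. The second is nonnegative and of finite rank. Hence $\mathcal{L}$ is invertible on $\Pi H^r$.

The implicit function theorem, applied to real even functions, now continues $q^0$ to a solution $q\in\Pi H^r$ for $V$ near $V_0$. Let $g$ be a difference quotient of $q$ for a small translation $\tau$. By \eqref{torus}, $\Pi\,\Gamma_0(q(\cdot+\tau),q)g$ is bounded in $H^r$. The operator acting on $g$ converges to the invertible operator $\Pi\nabla^2V(q)$ as $\tau\to0$, so $g$ is bounded in $H^r$. Thus $q\in H^{r+1}$, and by induction $q$ is smooth. The implicit function theorem in each $H^r$ gives the dependence on $\theta$ and $V$. This proves Proposition \ref{tori:prp}(ii).

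\subsection{The Symplectic Structure}
By \eqref{torus}, the function $A_j=[\partial_jV(q)]_-$ equals $\theta_ja_j^{-1}e^{-it_j}$ plus lower terms, and $q_j$ equals $a_je^{it_j}$ plus lower terms. The coefficients of the form
\[
\sum_jdA_j\wedge dq_j=i\sum_jdp_j\wedge dq_j
\]
are therefore purely imaginary, with spectrum in $\{k\preceq0\}$. So they are independent of $t$, and the form equals its average
\[
\sum_jd(\theta_ja_j^{-1}e^{-it_j})\wedge d(a_je^{it_j})=\sum_jd\theta_j\wedge(d\log a_j+i\,dt_j).
\]
Taking imaginary parts shows that $\kappa$ is symplectic, and in particular an immersion. It is injective for $V_0$ by Step 4. Hence it is an embedding of $\Omega\times\T^N$ for all $V$ near $V_0$.

Likewise, $\langle A,\partial_{t_j}q\rangle$ has spectrum in $\{k\preceq0\}$, mean $i\theta_j$ and real part $\frac12\partial_{t_j}V(q)$. It must equal $i\theta_j+\partial_{t_j}[V(q)]_-$. Its imaginary part gives the formula for $\partial_{t_j}S$, which proves part (iii).

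By (iii), $q'^Tp'$ is symmetric. Hence
\begin{equation}\label{Jabs}
|J_\epsilon|^2=\det(q'^Tq'+\epsilon^2p'^Tp')>0\qquad(\epsilon>0).
\end{equation}
Also $q'(0)=0$ by evenness, so $J_\epsilon(0)$ is real. For $V=|x|^2$ one finds
\begin{gather}\label{gauss}
2a_j^2=\theta_j,\qquad q_j=2a_j\cos t_j,\qquad p_j=-2a_j\sin t_j,\\
J_\epsilon=\prod_j2a_j(\epsilon\cos t_j+i\sin t_j).\notag
\end{gather}
The convex hull of $\mathcal{F}$ and $|x|^2$ is again admissible. In it, join $V$ to $V_0$ by a segment, and then $V_0$ to $|x|^2$ by a segment. We call this the \emph{standard path}. The second segment consists of regular potentials, so the tori vary continuously along the whole path, by (i) and (ii). Part (iv) now follows from \eqref{Jabs} and \eqref{gauss}. This completes the proof of Proposition \ref{tori:prp}.

\subsection{The Oscillatory Integrals}
We use the following form of stationary phase \cite[Theorem 7.7.5]{hor}. Suppose that $\im f\geq0$, that $\im f$ vanishes on the support of $g$ only at $t_0$, and that $t_0$ is a nondegenerate critical point of $f$. Then
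\[
\int e^{if/h}g\,dt\sim(2\pi h)^{N/2}e^{if(t_0)/h}\det(-if''(t_0))^{-1/2}\bigl(g(t_0)+hg_1+\cdots\bigr).
\]
The expansion is locally uniform in parameters. The square root is continued from the positive definite matrices through symmetric matrices with positive definite real part.

The matrix $Z=p'-iq'$ is invertible, since $\det(-Z)=\overline{J_1}$. Introduce the complex vector fields $\delta_k=\sum_j(Z^{-1})_{jk}\partial_{t_j}$. For a vector field $v$ write $\mathcal{D}(v)=v+\frac12\dv v$.

\begin{proposition}[Oscillatory Integrals]\label{K:prp}
For smooth $b,\tilde b$ the following hold.
\begin{itemize}
\item[(i)] One has
\begin{align*}
x_kK_\lambda[b]&=K_\lambda[q_kb+h\mathcal{D}(i\delta_k)b],\\
-ih\partial_kK_\lambda[b]&=K_\lambda[p_kb+h\mathcal{D}(-\delta_k)b].
\end{align*}
\item[(ii)] $\overline{K_\lambda[b]}=K_\lambda[b^*]$, where $b^*(t)=\overline{b(-t)}$.
\item[(iii)] $(K_\lambda[b],K_\lambda[\tilde b])$ has an expansion in powers of $h$ whose coefficients are smooth functions of $\theta_\lambda$. Its leading term is $\int b\,\overline{\tilde b}\,dm$.
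\item[(iv)] Uniformly at $\delta$-noncaustic points, $K_\lambda[b]=O(1)$ and $K_\lambda[1]=\Delta^{1/2}P_\lambda^\infty+O(h)$.
\item[(v)] For $V=|x|^2$, $K_\lambda[1]$ is a positive multiple of $\psi_\lambda$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) Proposition \ref{tori:prp}(iii) gives $\partial_t\Phi=Z^T(x-q)$, that is, $\delta_k\Phi=x_k-q_k$. Integrating by parts,
\[
\int(x_k-q_k)e^{i\Phi/h}g\,dm=ih\int e^{i\Phi/h}\dv(g\delta_k)\,dm.
\]
The rows of the cofactor matrix of a Jacobian matrix are divergence free, so $\dv(\overline{J_1}\delta_k)=0$. For $g=\overline{J_1^{1/2}}b$ this gives $\dv(g\delta_k)=\overline{J_1^{1/2}}\mathcal{D}(\delta_k)b$, which proves the first formula. The second follows from $\partial_{x_k}\Phi=p_k+i(x_k-q_k)$.

(ii) Since $q$ is even and $p,S$ are odd, $\Phi(x,-t)=-\overline{\Phi(x,t)}$ and $J_1^{1/2}(-t)=\overline{J_1^{1/2}(t)}$.

(iii) The inner product of $e^{i\Phi(\cdot,t)/h}$ and $e^{i\Phi(\cdot,s)/h}$ is $(\pi h)^{N/2}e^{if/h}$, where
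\[
f=S(t)-S(s)-\tfrac12\langle p(t)+p(s),q(t)-q(s)\rangle+\tfrac i4|\kappa(t)-\kappa(s)|^2.
\]
Here $\im f>0$ for $s\neq t$ in $\T^N$, and $\re f=O(|t-s|^3)$ by the trapezoidal rule. By \eqref{Jabs}, stationary phase in $s$ contributes the leading factor $(4\pi h)^{N/2}/|J_1(t)|$. Integration over $t$ gives the claim.

(iv) The imaginary part of $\Phi$ vanishes exactly at the solutions of $q(t)=x$, and these are critical points. By the inverse function theorem they are uniformly separated, and $|q(t)-x|$ is bounded below away from them. At such a point,
\[
-i\Phi''=(q'-ip')^*q',\qquad\det(-i\Phi'')=\overline{J_1}J_0.
\]
For $0\leq\epsilon\leq1$, the matrix $(q'-ip')^*(q'-i\epsilon p')$ is symmetric with positive definite real part. Its determinant is $\overline{J_1}J_\epsilon$, and it is positive definite for $\epsilon=1$. The required square root is therefore $\overline{J_1^{1/2}}J_0^{1/2}$. The point contributes $(2\pi)^{-N/2}e^{iS/h}(b+O(h))/J_0^{1/2}$, as claimed.

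(v) By \eqref{gauss}, the integrand of $K_\lambda[1]$ is a positive constant times
\[
\prod_je^{i\lambda_jt_j}\exp\frac1h\Bigl(-\frac{x_j^2}{2}+2a_jx_je^{-it_j}-a_j^2e^{-2it_j}\Bigr).
\]
Now use the generating function $e^{2xs-s^2}=\sum_nH_n(x)s^n/n!$ of the Hermite polynomials.
\end{proof}

\section{The Recurrence Relations}\label{sec6}
In this section we show that, in the basis $\psi_\lambda$, the operators $x_j$ and $-ih\partial_j$ are quantizations of $q_j$ and $p_j$.

\subsection{Freud's Equations}
Let $\mathcal{H}_n$ be the span of the $\psi_\mu$ with $|\mu|_1\leq n$.

\begin{lemma}\label{mom:lem}
If $hn\leq C$, then $\|(1+|x|)^ru\|\leq C_r\|u\|$ for all $u\in\mathcal{H}_n$ and $r\geq0$.
\end{lemma}
\begin{proof}
Let $u=\Delta^{1/2}P\in\mathcal{H}_n\ominus\mathcal{H}_{n-1}$. Then $\langle x,\nabla P\rangle-nP$ has degree less than $n$, so
\[
\int\langle x,\nabla V\rangle|u|^2dx=h\int\dv(x|P|^2)\Delta\,dx=h(N+2n)\|u\|^2.
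\]
Hence $\|x_ju\|\leq C'\|u\|$. Multiplication by $x_j$ is block tridiagonal with respect to the degree, so $x_j:\mathcal{H}_n\to\mathcal{H}_{n+1}$ has norm at most $3C'$. Iterate.
\end{proof}

Let $\mathcal{H}_{j\lambda}$ be the span of the $\psi_\mu$ with $\mu-\lambda\in\mathcal{B}_j$. Put
\[
D_j=h\partial_j+\tfrac12\partial_jV,\qquad\alpha^\pm_{j\lambda}=(x_j\psi_\lambda,\psi_{\lambda\pm e_j}).
\]

\begin{lemma}\label{freud:lem}
Let all $\lambda_j$ be positive. Then $x_j\psi_\lambda\in\mathcal{H}_{j\lambda}$ and $\alpha_{j\lambda}^\pm>0$. The orthogonal projection of $(\partial_jV)\psi_\lambda$ onto $\mathcal{H}_{j\lambda}$ is
\begin{equation}\label{freudeq}
\sum_\pm\frac{\theta_{\lambda,j}\pm h/2}{\alpha^\pm_{j\lambda}}\,\psi_{\lambda\pm e_j},
\end{equation}
and its projection onto the span of the $\psi_\mu$ with $\mu\prec\lambda$ is $D_j\psi_\lambda$.
\end{lemma}
\begin{proof}
The order is translation invariant. So $x_j\psi_\mu$ involves only $\psi_\nu$ with $\nu\preceq\mu+e_j$, and the top coefficient is $a_{\mu\mu}/a_{\mu+e_j,\mu+e_j}$. The first assertions follow because $x_j$ is symmetric.

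Next, $D_j\psi_\mu=h\Delta^{1/2}\partial_jP_\mu$ involves only $\psi_\nu$ with $\nu\preceq\mu-e_j$. When $\mu_j>0$, the coefficient of $\psi_{\mu-e_j}$ is $h\mu_j/(x_j\psi_\mu,\psi_{\mu-e_j})$. The remaining assertions follow from $\partial_jV=D_j+D_j^*$.
\end{proof}

\subsection{Symbols}
A \emph{symbol} is a formal power series in $h$ whose coefficients are smooth functions of $(x,\theta,t)\in\R^N\times\Omega\times\T^N$. All their derivatives are required to grow at most polynomially in $x$, locally uniformly in $\theta$. A symbol acts on sequences $u=(u_\lambda)$ of functions of $x$ by
\[
(\Op(\sigma)u)_\lambda=\sum_{|k|\leq h^{-1/2}}\hat\sigma(x,\theta_\lambda+hk/2;k)\,u_{\lambda+k},
\]
where the Fourier coefficient is taken in $t$. This is well defined for small $h$ when $\theta_\lambda$ lies in a compact subset of $\Omega$. All estimates below are uniform on such subsets and in $V$.

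We write $u\equiv v$ if $\|u_\lambda-v_\lambda\|=O(h^M)$ for every $M$, once the formal series involved are truncated at a sufficiently high order. A sequence is \emph{bounded} if $\|(1+|x|)^ru_\lambda\|=O(1)$ for every $r$. By Lemma \ref{mom:lem}, $\psi=(\psi_\lambda)$ is bounded.

In $\Op(\sigma)\Op(\tau)u$, the coefficient of $u_{\lambda+k+l}$ is a sum of terms
\[
\hat\sigma(x,\theta-hl/2;k)\,\hat\tau(x,\theta+hk/2;l),\qquad\theta=\theta_\lambda+h(k+l)/2.
\]
Taylor's formula and the rapid decay of Fourier coefficients give, for bounded $u$,
\begin{gather}\label{moyal}
\Op(\sigma)\Op(\tau)u\equiv\Op(\sigma\#\tau)u,\\
\sigma\#\tau=\sigma\tau+\frac{h}{2i}\bigl(\langle\partial_t\sigma,\partial_\theta\tau\rangle-\langle\partial_\theta\sigma,\partial_t\tau\rangle\bigr)+\cdots.\notag
\end{gather}
The terms of the series are bidifferential operators. Each remainder is controlled by finitely many derivatives of $\sigma$ and $\tau$.

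\begin{lemma}\label{formal:lem}
There are vector symbols $y=\Pi y=q+O(h^2)$ and $\sigma=\nabla V(q)+O(h^2)$, independent of $x$, and a matrix symbol $\Gamma=\Gamma_0(x,q)+O(h^2)$, such that
\begin{align}
\nabla V(x)-\sigma-\Gamma\#(x-y)&=0,\label{f1}\\
\Pi\sigma-\Bigl(\theta_j\sum_\pm\frac{e^{\pm it_j}}{\hat y_j(\pm e_j)}\Bigr)_{j=1}^N&=0.\label{f2}
\end{align}
\end{lemma}
\begin{proof}
The leading terms satisfy \eqref{f2} exactly, by \eqref{torus}. They satisfy \eqref{f1} up to $O(h^2)$, because $\kappa$ is symplectic and so functions of $q$ Poisson commute.

Suppose that the left sides are $h^mr_1(x)$ and $h^mr_2$ modulo $h^{m+1}$. Add $h^my_m$, $h^m\sigma_m$ and $h^m\Gamma_m$ to $y$, $\sigma$ and $\Gamma$. The error of order $m$ in \eqref{f1} cancels if
\[
r_1(x)-\sigma_m+\Gamma_0(x,q)y_m=\Gamma_m(x)(x-q).
\]
By Taylor's formula this can be solved for $\Gamma_m$ provided that $\sigma_m=r_1(q)+\nabla^2V(q)y_m$. The error in \eqref{f2} then cancels if $\mathcal{L}y_m=-r_2-\Pi r_1(q)$, with $\mathcal{L}$ as in \eqref{lin}. This equation has a smooth solution, since $\mathcal{L}$ is invertible on every $\Pi H^r$, $r>N/2$.
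\end{proof}

\subsection{Stability}
We now prove that the formal solution describes the true recurrence coefficients.

\begin{proposition}[Recurrence Relations]\label{rec:prp}
Let $\varpi=-i(\sigma_--\frac12\sigma)=p+O(h^2)$. Then
\[
x_j\psi\equiv\Op(y_j)\psi,\qquad-ih\partial_j\psi\equiv\Op(\varpi_j)\psi.
\]
\end{proposition}
\begin{proof}
Truncate all series at order $M$, and let $u=x\psi-\Op(y)\psi$. This is a bounded vector-valued sequence with $u_{j,\lambda}\in\mathcal{H}_{j\lambda}$. By \eqref{moyal} and \eqref{f1},
\begin{equation}\label{ueq}
\Op(\Gamma)u=(\nabla V)\psi-\Op(\sigma)\psi+O(h^M).
\end{equation}

\emph{Step 1: a sign.} Put $\beta^\pm_{j\lambda}=\hat y_j(\theta_\lambda\pm he_j/2;\pm e_j)$. Its real part is positive and bounded away from zero for small $h$, and $(u_{j,\lambda},\psi_{\lambda\pm e_j})=\alpha^\pm_{j\lambda}-\beta^\pm_{j\lambda}$. By \eqref{f2}, the projection of $(\Op(\sigma_j)\psi)_\lambda$ onto $\mathcal{H}_{j\lambda}$ is given, up to $O(h^M)$, by \eqref{freudeq} with $\beta$ in place of $\alpha$. Hence \eqref{ueq} gives
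\begin{align}
\re\bigl((\Op(\Gamma)u)_\lambda,u_\lambda\bigr)
&=-\sum_{j,\pm}\bigl(\theta_{\lambda,j}\pm\tfrac h2\bigr)|\alpha^\pm_{j\lambda}-\beta^\pm_{j\lambda}|^2\re\frac{1}{\alpha^\pm_{j\lambda}\beta^\pm_{j\lambda}}+O(h^M)\notag\\
&\leq Ch^M.\label{sign}
\end{align}

\emph{Step 2: coercivity.} Let $\chi$ be a Lipschitz function with values in $[0,1]$, equal to $1$ on $[-1,1]^N$ and supported in $[-2,2]^N$. For a multi-index $\nu$ and an integer $L$, put
\[
\chi_\lambda=\chi((\lambda-\nu)/L),\qquad v_\lambda=\chi_\lambda u_\lambda,\qquad\|v\|^2=\sum_\lambda\|v_\lambda\|^2.
\]
In the sum $\sum_\lambda((\Op(\Gamma)v)_\lambda,v_\lambda)$, replace $\Gamma$ by $\Gamma_0(x,q(\theta_\nu,t))$. By Lemma \ref{mom:lem}, the error is $O(hL)\|v\|^2$. With $\tilde v(x,t)=\sum_\lambda v_\lambda(x)e^{-i\langle\lambda,t\rangle}$, Parseval's formula and Lemma \ref{coer:lem} show that the new sum is
\[
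\iint\langle\Gamma_0\tilde v,\overline{\tilde v}\rangle\,dx\,dm\geq\iint\eta(t)|\tilde v|^2dx\,dm=\sum_{j,\mu}\int\eta\,|f_{j\mu}|^2dm,
\]
where $f_{j\mu}(t)=e^{i\langle\mu,t\rangle}(\tilde v_j(\cdot,t),\psi_\mu)$. Since $v_{j,\lambda}\in\mathcal{H}_{j\lambda}$, the spectrum of $f_{j\mu}$ lies in $\mathcal{B}_j$. So the second part of Lemma \ref{coer:lem} applies. For $h$ small, depending on $L$, we obtain
\begin{equation}\label{garding}
\re\sum_\lambda\bigl((\Op(\Gamma)v)_\lambda,v_\lambda\bigr)\geq\tfrac c2\|v\|^2.
\end{equation}

\emph{Step 3: localization.} Define
\[
n(\nu)^2=\sum_{\lambda-\nu\in[-L,L]^N}\|u_\lambda\|^2,\qquad n^*(\nu)=\max_{|\nu'-\nu|\leq2h^{-1/2}}n(\nu').
\]
We have
\[
(\Op(\Gamma)v)_\lambda-\chi_\lambda(\Op(\Gamma)u)_\lambda=\sum_{|k|\leq h^{-1/2}}(\chi_{\lambda+k}-\chi_\lambda)\,\hat\Gamma(x,\theta_\lambda+hk/2;k)\,u_{\lambda+k}.
\]
By Lemma \ref{mom:lem}, the $k$th term has norm at most $CL^{-1}(1+|k|)^{-N-1}\|u_{\lambda+k}\|$. For each $k$, the cube $\nu+k+[-2L,2L]^N$ is covered by $2^N$ of the cubes occurring in $n^*(\nu)$. The $\ell^2$ norm of the right side over $\lambda\in\nu+[-2L,2L]^N$ is therefore at most $CL^{-1}n^*(\nu)$, with $C$ independent of $L$. Combining this with \eqref{sign} and \eqref{garding} gives
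\[
\tfrac c2\|v\|^2\leq CL^{-1}n^*(\nu)\|v\|+C_Lh^M.
\]
Now fix $L$ large. Since $n(\nu)\leq\|v\|$, we get
\[
n(\nu)\leq\tfrac12n^*(\nu)+Ch^{M/2}.
\]
Iterate this inequality $\lfloor h^{-1/4}\rfloor$ times. In the process $\theta_\nu$ moves by at most $2h^{1/4}$, so it stays in a compact subset of $\Omega$, where $n=O(1)$. It follows that $n(\nu)=O(h^{M/2})$. As $M$ is arbitrary, the first formula is proved.

By \eqref{ueq} and Lemma \ref{mom:lem}, we now have $(\nabla V)\psi\equiv\Op(\sigma)\psi$. The last part of Lemma \ref{freud:lem} then gives $D_j\psi\equiv\Op((\sigma_j)_-)\psi$. The second formula follows from $-ih\partial_j=-i(D_j-\frac12\partial_jV)$.
\end{proof}

\subsection{Functional Calculus}
From now on, symbols are independent of $x$. We treat two sequences at once:
\[
\Psi[b]=\Op(b)\psi\qquad\text{and}\qquad K[b]=(K_\lambda[b]).
\]
Let $X$ stand for $\Psi$ or $K$, and let $\ell$ be a real linear form on $\R^{2N}$. Then
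\begin{equation}\label{linform}
\ell^WX[b]\equiv X[T_\ell b],\qquad T_\ell=\ell\circ\kappa+h\mathcal{D}(v_\ell)+O(h^2).
\end{equation}
Here $T_\ell$ is a formal series of differential operators and $v_\ell$ is a vector field, both linear in $\ell$. For $K$ this is Proposition \ref{K:prp}(i). For $\Psi$ it follows from Proposition \ref{rec:prp} and \eqref{moyal}, with $T_\ell b=b\#\ell(y,\varpi)$. In that case $v_\ell$ is a constant multiple of the Hamiltonian vector field of $\ell\circ\kappa$, so it is divergence free.

\begin{proposition}[Functional Calculus]\label{calc:prp}
For $G\in C_c^\infty(\R^{2N})$ one has
\[
G^WX[b]\equiv X[T_Gb],\qquad T_G=G\circ\kappa+h\mathcal{D}(v_G)+O(h^2).
\]
Here $v_G$ at a point equals $v_\ell$, with $\ell$ the differential of $G$ at the image of that point under $\kappa$. For $m\geq1$, the coefficient of $h^m$ in $T_G$ is a differential operator whose coefficients are linear in the functions $(\partial^\gamma G)\circ\kappa$, $\gamma\neq0$. For $X=K$, only derivatives in $t$ occur.
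\end{proposition}
\begin{proof}
Put $f=\ell\circ\kappa$, and solve $\partial_sb_s=iT_\ell b_s$ with initial value $b$ as a formal series in $h$. Each coefficient of $b_s$ is $e^{isf}$ times a differential operator applied to $b$. This operator is polynomial in $(s,\ell)$, and for positive orders of $h$ it vanishes at $\ell=0$. To first order, the value at $s=1$ is
\[
e^{if}\bigl(b+h(i\mathcal{D}(v_\ell)-\tfrac12v_\ell f)b\bigr)=e^{if}b+h\mathcal{D}(ie^{if}v_\ell)b.
\]
Truncate $b_s$ at a high order. By \eqref{linform}, the $s$-derivative of $e^{i(1-s)\ell^W}X[b_s]$ has norm $O(h^M(1+|\ell|)^{C_M})$, because $e^{i(1-s)\ell^W}$ is unitary and the remainders involve finitely many derivatives of $b_s$. Integrating over $0\leq s\leq1$ proves the formula for $G=e^{i\ell}$, with an error polynomial in $\ell$. The general case follows from the Fourier representation $G^W=\int\hat G(\ell)e^{i\ell^W}d\ell$.
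\end{proof}

\section{Proofs of the Main Theorems}\label{sec7}
\subsection{Proof of Theorem \ref{C:thm}}
Apply Proposition \ref{calc:prp} with $X=\Psi$ and $b=1$. Since $v_G$ is divergence free in this case,
\begin{equation}\label{egorov}
G^W\psi\equiv\Op(\tau_G)\psi,\qquad\tau_G=T_G1=G\circ\kappa+O(h^2).
\end{equation}
In particular, $(G^W\psi_\lambda,\psi_{\lambda+k})=\hat\tau_G(\theta_\lambda+hk/2;k)+O(h^\infty)$. The points $\theta_\lambda$ become dense as $h\to0$, so these matrix elements determine $\tau_G$ order by order. If $G$ is real, then $G^W$ is symmetric, and so $\tau_G$ is real.

The map $\kappa$ is a diffeomorphism onto an open set. Hence every real smooth function on $\Omega\times\T^N$ agrees on $\Omega'\times\T^N$ with $G\circ\kappa$ for some real $G\in C_c^\infty(\R^{2N})$. We can therefore choose $I_{j,0},I_{j,2},I_{j,3},\ldots$ successively so that $\tau_{I_j}=\theta_j$ on $\Omega'\times\T^N$ to all orders. Then
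\begin{equation}\label{eigen}
I_j^W\psi_\mu\equiv\theta_{\mu,j}\psi_\mu\qquad\text{locally uniformly for }\theta_\mu\in\Omega'.
\end{equation}
The operators $I_{j,m}^W$ are uniformly bounded, so this gives the stated estimate.

If $G$ is the Moyal commutator of $I_j$ and $I_k$, then \eqref{eigen} gives $\tau_G=0$ on $\Omega'\times\T^N$. By \eqref{egorov} and induction on the order, $G$ vanishes on $\kappa(\Omega'\times\T^N)$.

\subsection{Proof of Theorem \ref{B:thm}}
Fix $\delta>0$ such that the closed ball of radius $4\delta$ about each point of $\Theta$ lies in $\Omega'$. Given $\lambda$, let $\mathsf{E}$ be the orthogonal projection onto the span of the $\psi_\mu$ with $|\theta_\mu-\theta_\lambda|\leq3\delta$. Its rank is $O(h^{-N})$. We first show that the remaining basis functions play no role.

\begin{lemma}\label{span:lem}
For smooth $b$, one has $\|(1-\mathsf{E})K_\lambda[b]\|=O(h^\infty)$.
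\end{lemma}
\begin{proof}
For $z=(z',z'')\in\R^{2N}$, consider the coherent state
\[
\varphi_z(x)=(\pi h)^{-N/4}\exp\Bigl(\frac ih\langle z'',x-z'\rangle-\frac{|x-z'|^2}{2h}\Bigr).
\]
We use two standard facts (see \cite{zwo}). First,
\[
\|f\|^2=(2\pi h)^{-N}\int|(f,\varphi_z)|^2dz.
\]
Second, if $G\in C_c^\infty$ is constant on a ball of fixed radius about $z$, then $G^W\varphi_z=G(z)\varphi_z+O(h^\infty)$, with an error that decays rapidly as $|z|\to\infty$.

Let $U_r=\kappa(\{|\theta-\theta_\lambda|<r\}\times\T^N)$. Since $K_\lambda[b]$ is a superposition of the $\varphi_z$, $z\in U_\delta$, with coefficients $O(h^{-N/4})$, it suffices to prove that $\|(1-\mathsf{E})\varphi_z\|=O(h^\infty)$ on $U_\delta$.

Take a real $G$ supported in $U_{3\delta/2}$ and equal to $1$ near $\overline{U_\delta}$. By Proposition \ref{calc:prp} and the injectivity of $\kappa$, the symbol $\tau_G$ vanishes for $|\theta-\theta_\lambda|\geq3\delta/2$. Hence
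\begin{equation}\label{far}
(\varphi_z,\psi_\mu)=O(h^\infty)\qquad\text{if }z\in U_\delta\text{ and }2\delta\leq|\theta_\mu-\theta_\lambda|\leq4\delta.
\end{equation}
Let $Y$ be one of the operators $x_j$, $-ih\partial_j$. By Proposition \ref{rec:prp}, up to $O(h^\infty)$ in operator norm, $(1-\mathsf{E})Y\mathsf{E}$ is a sum of operators $(\cdot,\psi_\mu)\psi_\nu$ with bounded coefficients and $|\theta_\mu-\theta_\nu|\leq h^{1/2}$. Both indices then lie in the range of \eqref{far}. The same is true of the adjoint, so $[Y,\mathsf{E}]\varphi_z=O(h^\infty)$.

The operators $B_j=x_j-z_j'+i(-ih\partial_j-z_j'')$ annihilate $\varphi_z$. By the spectral gap of the harmonic oscillator, $\sum_j\|B_jf\|^2\geq2h\|f\|^2$ for $f\perp\varphi_z$. Since $B_j\mathsf{E}\varphi_z=O(h^\infty)$, it follows that
\[
\mathsf{E}\varphi_z=e(z)\varphi_z+O(h^\infty),\qquad e(z)=\|\mathsf{E}\varphi_z\|^2.
\]
Taking norms gives $e=e^2+O(h^\infty)$. The function $e$ is continuous and $U_\delta$ is connected. So either $e=1+O(h^\infty)$ throughout $U_\delta$, which is our claim, or $e=O(h^\infty)$ throughout $U_\delta$.

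To exclude the second case, take a real $G$ supported in $U_{\delta/2}$ and equal to $1$ on $U_{\delta/4}$. Then $\psi_\lambda=G^W\psi_\lambda+O(h^\infty)$ by Proposition \ref{calc:prp}. Since $|(\psi_\lambda,\varphi_z)|^2\leq e(z)$, we get
\[
1=\|\psi_\lambda\|^2\leq(2\pi h)^{-N}\int_{U_\delta}e(z)\,dz+O(h^\infty).\qedhere
\]
\end{proof}

Next we apply Proposition \ref{calc:prp} with $X=K$ and $G=I_j$. On $\Omega'\times\T^N$, Proposition \ref{tori:prp}(iii) gives Hamilton's equations
\[
\frac{\partial I_{j,0}}{\partial p_k}=\frac{\partial q_k}{\partial t_j},\qquad
\frac{\partial I_{j,0}}{\partial q_k}=-\frac{\partial p_k}{\partial t_j}.
\]
By Proposition \ref{K:prp}(i), the corresponding vector field is
\[
v_{I_{j,0}}=\sum_k\Bigl(-i\frac{\partial p_k}{\partial t_j}-\frac{\partial q_k}{\partial t_j}\Bigr)\delta_k=-i\sum_kZ_{kj}\delta_k=-i\partial_{t_j}.
\]
The symmetric operator $\mathcal{N}=h^{-2}\sum_j(I_j^W-\theta_{\lambda,j})^2$ therefore satisfies
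\[
\mathcal{N}K_\lambda[b]\equiv K_\lambda\Bigl[\Bigl(-\sum_j\partial_{t_j}^2+h\mathcal{M}_1+h^2\mathcal{M}_2+\cdots\Bigr)b\Bigr].
\]
The $\mathcal{M}_m$ are differential operators in $t$ that depend smoothly on $\theta$.

This formal operator has an eigenfunction $b=1+hb_1+\cdots$ with eigenvalue $\varepsilon=h\varepsilon_1(\theta)+\cdots$. Indeed, the equation of order $m$ says that $-\sum_j\partial_{t_j}^2b_m$ equals $\varepsilon_m$ plus known terms. We choose $\varepsilon_m$ so that the mean vanishes, and then solve for $b_m$. Thus $(\mathcal{N}-\varepsilon)K_\lambda[b]\equiv0$.

On the other hand, \eqref{eigen} gives $\mathcal{N}\psi_\mu\equiv|\mu-\lambda|^2\psi_\mu$ for the $\psi_\mu$ in the range of $\mathsf{E}$. Hence $(K_\lambda[b],\psi_\mu)=O(h^\infty)$ for all such $\mu\neq\lambda$. By Lemma \ref{span:lem},
\[
K_\lambda[b]\equiv c_\lambda\psi_\lambda,\qquad c_\lambda=(K_\lambda[b],\psi_\lambda).
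\]

It remains to determine $c_\lambda$. Since $\psi_\lambda$ is real, $c_\lambda^2=\int K_\lambda[b]^2dx+O(h^\infty)$. By Proposition \ref{K:prp}(ii) and (iii), this has an expansion $1+hc_1(\theta_\lambda)+\cdots$ with smooth coefficients. After dividing $b$ by the formal square root of this series, we have $b_0=1$ and $c_\lambda=\pm1+O(h^\infty)$. In particular,
\[
(K_\lambda[1],\psi_\lambda)=\pm1+O(h).
\]
By compactness, this estimate is uniform along the standard path from $V$ to $|x|^2$. For fixed $h$ and $\lambda$, the left side is continuous along the path, and it is positive at the endpoint by Proposition \ref{K:prp}(v). So the sign is $+$, and $\psi_\lambda\equiv K_\lambda[b]$. Since $\|K_\lambda[b_m]\|=O(1)$, the $L^2$ estimate follows.

For the uniform estimate, note that $\psi_\lambda$ and $K_\lambda[b_m]$ have $H^{2N}$ norms bounded by a fixed power of $1/h$. For $K_\lambda[b_m]$ this is clear from \eqref{K}. For $\psi_\lambda$, write $h\partial_j=D_j-\frac12\partial_jV$. By Lemmas \ref{mom:lem} and \ref{freud:lem}, $D_j$ maps $\mathcal{H}_n$ to itself with norm $O(h^{-N/2})$ when $hn$ is bounded, and the bound follows from Lemma \ref{mom:lem}. The inequality $\sup|f|\leq C\|f\|^{1/2}\|f\|_{H^{2N}}^{1/2}$ now shows that $\sup|\mathcal{E}_\lambda^{(M')}|=O(h^M)$ for $M'$ large. The terms with $M\leq m<M'$ are $O(h^{M-N/2})$, because $|K_\lambda[b_m]|\leq Ch^{-N/2}$.

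\subsection{Proof of Theorem \ref{A:thm}}
Apply Theorem \ref{B:thm} with $M\geq N/2+1$, so that the remainder is $O(h)$ uniformly on $\R^N$. By Proposition \ref{K:prp}(iv), at $\delta$-noncaustic points the terms with $m\geq1$ are $O(h)$, and the term with $m=0$ is $\Delta^{1/2}P_\lambda^\infty+O(h)$.

\end{document}
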